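\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cU}{\mathscr{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\len}{\mathrm{len}}
\newcommand{\modp}{\mathrm{mod}(p)}

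\title[A generic Taylor theorem modulo $p$]{A generic Taylor theorem \\ for area minimizing surfaces modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J.~Taylor proved that the singular set of an area minimizing surface modulo $3$ in $\R^3$ consists of disjoint regular curves. For larger moduli it is an open problem whether the singular curves can run into vertices. We prove that, for every $p$ and for an open and dense set of metrics on a closed three-manifold, no homologically area minimizing surface modulo $p$ has a vertex. Thus Taylor's theorem holds generically for all odd $p$, while for even $p$ the only exceptions are finitely many flat singular points. The reason is combinatorial: the link of a vertex is a bipartite planar graph, and Euler's formula produces a bounded Jacobi field which is not a translation. We also show, in every metric, that a vertex cannot be formed by triple junctions alone.
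\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Currents modulo $p$ give a formulation of Plateau's problem in which several minimal sheets may meet along a curve. This paper is about the points where such curves could meet each other. We use the terminology of \cite{DLHMS}, we fix $p\geq 3$, and we always represent a class $\modp$ by a current with multiplicities at most $p/2$.

\begin{definition}\label{d:vertex}
Let $\Sigma$ be a closed smooth $3$-manifold and $g$ a smooth metric on it. A \emph{$g$-minimizer} is a $2$-dimensional cycle $\modp$ which has least mass in its class in $H_2(\Sigma;\Z_p)$. A \emph{vertex cone} is a $2$-dimensional area minimizing cone $\modp$ in $\R^3$ which is not invariant under any translation. A point is a \emph{vertex} of $T$ if some tangent cone to $T$ there is a vertex cone.
\end{definition}

Following \cite{odd,even}, we say that $\Sing(T)$ is a \emph{classical free boundary} near a point if $T$ is there the sum of $p$ oriented $C^{1,\alpha}$ sheets, repetitions being allowed, which have the same oriented boundary and are otherwise disjoint or equal. A singular point is \emph{flat} if it has a planar tangent cone. The following is known about area minimizing hypersurfaces $\modp$ of dimension $m$.
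\begin{itemize}
\item[(a)] For $p=3$ there are no vertex cones, and when $m=2$ the whole singular set is a classical free boundary \cite{Taylor}. For $p=4$ the current is locally a sum of two minimizers $\mathrm{mod}(2)$ \cite{White79}, so again there are no vertex cones.
\item[(b)] For every $p$, the singular set is a classical free boundary outside a closed set of dimension at most $m-2$. This is due to De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{odd,even}; see also Minter and Wickramasekera \cite{MW}.
\item[(c)] Flat singular points occur only for even $p$ \cite{White86}. When $m=2$ they form a discrete set, and Skorobogatova, Spolaor and Stuvard describe the surface near each of them \cite{SSS}; see also \cite{KMW}.
\end{itemize}
For $m=2$, what separates these results from Taylor's is therefore the possible presence of vertices. De Lellis \cite{DL} singles out the existence of vertex cones as the most basic open question on these singularities, and its analogue in higher codimension is the obstruction pointed out in \cite{DMS}. To our knowledge, vertices have not been excluded for any $p\geq5$, even under a genericity assumption. Our main result does so for all $p$ and generic metrics.

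\begin{theorem}\label{t:generic}
Let $p\geq 3$ and let $\Sigma$ be a closed smooth $3$-manifold. There is a set of metrics on $\Sigma$, open and dense in the $C^\infty$ topology, such that for each $g$ in it no $g$-minimizer $T$ has a vertex. In particular:
\begin{itemize}
\item[(i)] if $p$ is odd, $\Sing(T)$ is a finite union of disjoint embedded closed curves, and it is a classical free boundary near each of its points;
\item[(ii)] if $p$ is even, $\Sing(T)$ is locally a classical free boundary outside a finite set of flat singular points.
\end{itemize}
\end{theorem}

The second result needs no genericity. It extends Taylor's classification to triple junctions with arbitrary multiplicities, hence with arbitrary angles.

\begin{theorem}\label{t:triple}
For every $p$, each vertex cone has a singular ray along which at least four distinct sheets meet.
\end{theorem}

\begin{corollary}\label{c:triple}
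Let $T$ be an $m$-dimensional area minimizing current $\modp$ in a smooth Riemannian manifold of dimension $m+1$. Assume that exactly three distinct sheets meet at each point of its classical free boundary. Then the interior singular points which are neither flat nor on the classical free boundary form a set of Hausdorff dimension at most $m-3$, which is empty if $m=2$.
\end{corollary}

These results do not answer De Lellis' question in full. We do not know whether there are vertex cones with junctions of four or more sheets; Theorem \ref{t:generic} shows that, if they exist, they disappear after a small change of the metric. We also make no attempt to perturb away the flat points in (ii).

The closest earlier results are White's generic regularity theorem for unoriented surfaces \cite{White85} and the generic regularity theorems for integral hypersurfaces, which start with \cite{HS,Smale}. The latter rest on the maximum principle and on a positive Jacobi field. Here no ordering of minimizers is available, and we count Jacobi fields instead. The idea of reading the persistence of a singular point off the growth of a Jacobi field appears in the work of Li and Wang \cite{LW}. The competitor used for Theorem \ref{t:triple} is a weighted version of the medial axis construction of De Lellis and Glaudo \cite{DG}, which is in turn related to the paired calibrations of \cite{LM}. Other borrowed tools are credited where they are used.

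\section{Synopsis}\label{s:synopsis}

We write $\Theta_T(q)$ for the density of $T$ at $q$ and $T_{q,r}$ for its rescalings in a chart. We use the following known facts. They are stated in the literature for submanifolds of Euclidean space, and apply to converging metrics by Nash's theorem.

\begin{itemize}
\item[(R1)] Let $g_j\to g$ smoothly, and let $T_j$ be area minimizing $\modp$ for $g_j$, with no boundary $\modp$ and locally bounded mass. Then a subsequence converges, as flat chains $\modp$ and as varifolds, to a current which is area minimizing $\modp$ for $g$ \cite[Section 5]{DLHMS}. The monotonicity formula holds with uniform constants, so the density is upper semicontinuous along such sequences.
\item[(R2)] A translation invariant area minimizing cone $\modp$ in $\R^3$ is either a plane of multiplicity at most $p/2$, or an \emph{open book} $\sum_i k_i\llbracket H_i\rrbracket$. In the second case the $H_i$ are at least three distinct half-planes with the same \emph{oriented} boundary, $1\le k_i<p/2$, $\sum_i k_i=p$, and the unit conormals satisfy $\sum_i k_i\eta_i=0$ \cite[Proposition 3.5]{odd}.
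\item[(R3)] If a tangent cone is a plane of multiplicity less than $p/2$, the point is regular \cite{White86}. If it is an open book, the singular set is locally a classical free boundary, along which distinct sheets meet transversally \cite{odd}, \cite[Theorem C]{MW}. These are $\eps$-regularity theorems with $C^{1,\alpha}$ estimates, valid in every dimension. Hence, if the limit in (R1) has one of these two forms near a point, so does $T_j$ for large $j$, and its sheets, repeated according to multiplicity, converge in $C^1$ up to the free boundary.
\item[(R4)] If $p$ is even, a Euclidean minimizer which is sufficiently close in $\bB_1$ to a plane of multiplicity $p/2$ has density at most $p/2$ at every point of $\bB_{1/2}$ \cite[Theorem A]{MW}.
\end{itemize}

The first step describes vertex cones. The link of such a cone $\bC$ is a stationary integral $1$-varifold, hence a finite geodesic net $\Lambda$ \cite{AA}. We call \emph{nodes} the points of $\Lambda$ where at least three edges meet. The cones over nodes and edges are the \emph{rays} and the \emph{sheets} of $\bC$. For each edge $e$ fix a unit normal $\nu_e$ to its sheet, and set
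\begin{equation}\label{e:Z}
\cZ:=\big\{(c_e)_e \,:\, \text{for each node $v$ there is $X_v\perp v$ with $c_e=X_v\cdot\nu_e$ for all $e\ni v$}\big\}.
\end{equation}
These are the parallel displacements of the sheets which keep all junctions together. Translations give a $3$-dimensional subspace of $\cZ$.

\begin{proposition}[Vertex cones]\label{p:cones}
Let $\bC$ be a vertex cone.
\begin{itemize}
\item[(i)] $\spt(\bC)$ is the $2$-skeleton of the normal fan of a convex $3$-dimensional polytope $P$. The multiplicity of a sheet is the length of the dual edge of $P$, and it is less than $p/2$.
\item[(ii)] $\Lambda$ is a simple, connected and bipartite graph whose edges are shorter than $\pi$.
\item[(iii)] $\dim\cZ\geq4$.
\item[(iv)] $\Theta_\bC(0)>p/2$, and $\Theta_\bC\le p/2$ away from $0$.
\end{itemize}
Moreover, the vertex cones of density at most $\Theta_0$ form a compact set for each $\Theta_0$.
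\end{proposition}

By (R2) and (iv), vertices are exactly the points of density larger than $p/2$. The second step controls the surface near a vertex, uniformly along sequences.

\begin{proposition}[Asymptotics]\label{p:asymptotics}
For each $\Theta_0$, only finitely many numbers in $]p/2,\Theta_0]$ are densities of vertex cones. Let $T_j\to T$ be as in {\rm (R1)}, and let $q_j\to q$ satisfy $\Theta_{T_j}(q_j)=\Theta_T(q)>p/2$. Then $T$ has a unique tangent cone $\bC$ at $q$, and $(T_j)_{q_j,r_j}\to\bC$ for every sequence $r_j\downarrow0$.
\end{proposition}

The group $H_2(\Sigma;\Z_p)$ is finite, so from now on we fix a homology class and consider only minimizers in it. Let $\cU$ be the set of metrics $g$ for which all $g$-minimizers have the same mass measure. In that case we speak of \emph{the} minimizer, since only its varifold will matter.

Every metric $g$ is a limit of metrics $(1+u)g\in\cU$. To see this, take a separable Banach space which embeds continuously in $C^\infty(\Sigma)$ and densely in $C^0(\Sigma)$. The function $u\mapsto\min_T\int(1+u)\,d\|T\|_g$ is concave and continuous near $0$ in this space. By Mazur's theorem it is G\^ateaux differentiable on a dense set. At a point of differentiability, the mass measure of each minimizer represents the differential, and so it is unique.

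The third step is the heart of the paper.

\begin{proposition}[Vertices do not persist]\label{p:persist}
Let $g_*\in\cU$, and let $q$ be a vertex of its minimizer $T_0$. Every neighborhood of $g_*$ contains a metric $g_0\in\cU$, with the same minimizer $T_0$, which has the following property. There are metrics $g_j\in\cU$ converging to $g_0$ whose minimizers $T_j$ admit no sequence of points $q_j\to q$ with $\Theta_{T_j}(q_j)=\Theta_{T_0}(q)$.
\end{proposition}

If the vertex persisted, the normalized differences between $T_j$ and $T_0$ would converge to a solution of the inhomogeneous Jacobi equation which, at $q$, is a translation plus a decaying term. Since $\dim\cZ>3$, there is a singular Jacobi field which pairs trivially with all such solutions, and a suitable choice of the $g_j$ makes this impossible. The argument takes place in a small ball around $q$, so flat singular points elsewhere play no role.

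Part 1 contains the proofs of Proposition \ref{p:cones}, Theorem \ref{t:triple} and Corollary \ref{c:triple}, and the construction of the singular Jacobi field. In Part 2 we prove Propositions \ref{p:asymptotics} and \ref{p:persist}, and then Theorem \ref{t:generic}.

\part{Cones and linear theory}

\section{Vertex cones}

\subsection{Proof of Proposition \ref{p:cones}}
Call \emph{chambers} the components of $\R^3\setminus\spt(\bC)$. We define a vector $w$, constant on each chamber, by requiring that $w$ increase by $kn$ when a sheet of multiplicity $k$ is crossed in the direction of its unit normal $n$. Near each ray $\bC$ is an open book, and the balancing condition in (R2) says that the jumps around the ray add up to zero. So $w$ is well defined up to a constant.

The function $h(x):=w(x)\cdot x$ is continuous. It is convex on each segment which misses the rays and crosses the sheets transversally, hence it is convex. Thus $h$ is the support function of a polytope $P$, and $\spt(\bC)$ is the set where $h$ is not differentiable. If $P$ were contained in a plane, $\bC$ would be invariant in the normal direction. So $P$ is $3$-dimensional, and its vertices, edges and faces correspond to chambers, sheets and rays. Each sheet ends on two rays, so its multiplicity is less than $p/2$ by (R2). This proves (i).

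The net $\Lambda$ is the dual graph of $P$, so it is simple and connected and its edges are shorter than $\pi$. By (R2), the sheets at a given ray either all orient it away from the origin or all orient it towards the origin. A sheet does one thing on its first ray and the opposite on the second. Hence $\Lambda$ is bipartite, which proves (ii).

If $\Lambda$ has $V$ nodes and $E$ edges, Euler's formula for simple bipartite planar graphs gives $E\le 2V-4$. The vectors $X_v\perp v$ in \eqref{e:Z} are $2V$ unknowns, subject to the $E$ equations $(X_v-X_{v'})\cdot\nu_e=0$, one for each edge $e=vv'$. They are determined by the $c_e$, because the normals at $v$ span $v^\perp$. This proves (iii).

The density is $p/2$ on the rays and smaller on the sheets. By the monotonicity formula $\Theta_\bC(0)\geq p/2$, and equality would make $\bC$ invariant along a ray. This proves (iv). Finally, a limit of vertex cones is an area minimizing cone, and it is not translation invariant by (R2), (R3) and (R4). \qed

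\subsection{Proof of Theorem \ref{t:triple}}
Assume that three sheets meet along every ray, so that all faces of $P$ are triangles. They have perimeter $p$ by (R2). The vertices of $P$ have even degree, since $\Lambda$ is bipartite, and one of them has degree at most $5$. So some vertex $w_0$ has exactly four neighbors $w_1,\dots,w_4$, listed in cyclic order. Set $k_i:=|w_i-w_0|$.

There are labels $a(w)\in\Z_p$ such that $\bC$ is the boundary $\modp$ of the chain with multiplicity $a(w)$ on the chamber of $w$. Write $|\cdot|_p$ for the distance to $0$ in $\Z_p$. An interface between labels $a$ and $a'$ has multiplicity $|a-a'|_p$. By (R2), the label changes in the same sense across all the sheets around a ray. Hence, after renumbering, $a(w_i)=a(w_0)+(-1)^ik_i$. Set $d_{ij}:=|a(w_i)-a(w_j)|_p$. Since $w_iw_{i+1}$ is an edge of $P$, while $w_0,w_i,w_{i+2}$ are not collinear,
\begin{equation}\label{e:diagonals}
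d_{i,i+1}=|w_i-w_{i+1}|,\qquad d_{i,i+2}\le|k_i-k_{i+2}|<|w_i-w_{i+2}|.
\end{equation}

The chamber of $w_0$ is $K=\{\lambda>0\}$, where $\lambda(x):=\min_i(w_0-w_i)\cdot x$. Let $K_i$ be the part of $\overline K$ where the minimum is attained by $i$. For large $R$ set
\[
\sigma(r):=\min\{1,(1-R^{-1}\log r)_+\},\qquad \Omega:=\{x\in K:\lambda(x)<\sigma(|x|)\},\qquad S:=K\cap\partial\Omega .
\]
The set $\Omega$ is bounded and contains $K\cap\bB_{1/p}$. We change the label on $K_i\cap\Omega$ to $a(w_i)$. This removes the interface $\partial K\cap\overline\Omega$, and creates the interfaces $S\cap K_i$ and $K_i\cap K_j\cap\Omega$.

Apply the divergence theorem to the constant field $w_0-w_i$ on $K_i\cap\Omega$ and sum over $i$. The outer normal of $K_i$ along $K_i\cap K_j$ is $(w_j-w_i)/|w_j-w_i|$. So the change of mass equals
\begin{equation}\label{e:change}
\sum_i\int_{S\cap K_i}\big(k_i-(w_0-w_i)\cdot n\big)+\sum_{i<j}\big(d_{ij}-|w_i-w_j|\big)\,\Ha^2(K_i\cap K_j\cap\Omega),
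\end{equation}
where $n$ is the outer normal of $\Omega$. On $S\cap K_i$ it is parallel to $w_0-w_i-\sigma'(|x|)x/|x|$. Hence the first sum is at most $C\int\sigma'(r)^2r\,dr\le C/R$. By \eqref{e:diagonals}, no term in the second sum is positive.

If $K_1\cap K_3$ or $K_2\cap K_4$ has positive area, the second sum is bounded above by a negative constant independent of $R$. For large $R$ this contradicts minimality.

Otherwise, the graph of $\lambda$ over a quadrilateral cross-section of $K$ has no ridge between opposite faces, so it is a pyramid. The four $K_i$ then meet along a ray inside $K$. Near a point of this ray in $\bB_{1/p}$, the competitor consists of four half-planes. Turning around the ray, the label jumps alternately by $-d_{i,i+1}$ and $+d_{i,i+1}$, because $d_{i,i+1}=p-k_i-k_{i+1}$. So the half-planes do not all induce the same orientation on the ray, and by (R2) this cone is not minimizing. A local modification saves an amount of mass independent of $R$, and we reach a contradiction again. \qed

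\begin{remark}
The assumption enters only through the equality in \eqref{e:diagonals}. If $w_iw_{i+1}$ is a diagonal of a larger face, then $d_{i,i+1}>|w_i-w_{i+1}|$, and \eqref{e:change} contains a positive term which diverges with $R$.
\end{remark}

\subsection{Proof of Corollary \ref{c:triple}}
A tangent cone whose spine has dimension exactly $m-2$ is of the form $\bC\times\R^{m-2}$, with $\bC$ a vertex cone. By Theorem \ref{t:triple} and (R3), $T$ would then have free boundary points with at least four distinct sheets. So there are no such tangent cones. Points with a tangent cone whose spine has dimension $m$ or $m-1$ are regular, flat, or on the classical free boundary. The conclusion follows from Almgren's stratification theorem. \qed

\section{Jacobi fields near a vertex cone}\label{s:linear}

Fix a vertex cone $\bC$. From now on each edge is repeated according to its multiplicity, so that exactly $p$ edges meet at each node. Copies of the same edge are called \emph{parallel}, and they are given the same normal $\nu_e$. Let $H_e$ be the sheet over $e$. A function on $\bC$ is a family $\varphi=(\varphi_e)$ of functions on the $H_e$, and integrals over $\bC$ include a sum over $e$. We write $r=|x|$, and $\vartheta$ for the angular distance to the nearest ray of $H_e$.

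We call $\varphi$ \emph{admissible} if along the ray through each node $v$ there is a field $X\perp v$ with $\varphi_e=X\cdot\nu_e$ for all $e\ni v$. All functions and test functions below are admissible and locally $H^1$. The elements of $\cZ$ are the admissible functions which are constant on each sheet.

\subsection{Graphs over the cone}
We use a variant of the partial hodograph transform of \cite{KNS}. Fix $\vartheta_0$ smaller than a third of the length of the shortest edge, and a cutoff $\chi(\vartheta)$ which equals $1$ near $0$ and is supported in $[0,\vartheta_0[$. Near the ray through $v$, let $\eta_e$ be the constant conormal of $H_e$ along that ray, and set
\[
X(r,\vartheta):=\Big(\sum_{e\ni v}\nu_e\otimes\nu_e\Big)^{-1}\sum_{e\ni v}\varphi_e(r,\vartheta)\,\nu_e,\qquad
U_e[\varphi]:=\varphi_e\nu_e+\chi(\vartheta)(X\cdot\eta_e)\eta_e ,
\]
where the inverse is taken on $v^\perp$. For $\vartheta\geq\vartheta_0$ set $U_e[\varphi]:=\varphi_e\nu_e$. On a ray all the $U_e$ are equal to $X$. Hence
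\[
T_\varphi:=\sum_e(\mathrm{id}+U_e[\varphi])_\sharp\llbracket H_e\rrbracket
\]
has no boundary $\modp$ along the displaced rays.

For $\vartheta<\vartheta_0$, the pointwise norms $|\varphi|$ and $|\nabla\varphi|$ are understood to include all the $p$ components with the same coordinates $(r,\vartheta)$. We set
\[
[\varphi]:=|\nabla\varphi|+\frac{|\varphi|}{r},\qquad \|\varphi\|_s:=\Big(s^{-2}\int_{\{s<r<2s\}}|\varphi|^2\Big)^{1/2},\qquad \bQ_0(\varphi,\zeta):=\int_\bC\nabla\varphi\cdot\nabla\zeta .
\]
Let $A_g(\varphi)$ be the sum of the areas of the sheets of $T_\varphi$ in a metric $g$.

\begin{lemma}\label{l:graphs}
\begin{itemize}
\item[(i)] If the sheets of a minimizer $T$ are sufficiently $C^1$-close to those of $\bC$ in an annulus, in the sense of {\rm (R3)}, then $T=T_\varphi$ in a smaller annulus. If parallel sheets are ordered by height, $\varphi$ is unique and depends continuously in $C^1$ on the sheets.
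\item[(ii)] If $[\varphi_0]+|g-g_{\rm eucl}|+r|Dg|+r^2|D^2g|\le\eps'$ and $\eps'$ is small, then
\[
\big|\delta^2A_g(\varphi_0)(\varphi,\zeta)-\bQ_0(\varphi,\zeta)\big|\le C\eps'\int[\varphi][\zeta].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) Write the $e$-th sheet as the graph of a function $u_e$ over a domain in the plane of $H_e$, and extend $u_e$ with small gradient. We must solve
\[
\varphi_e(x)=u_e\big(x+\chi(\vartheta)(X\cdot\eta_e)\eta_e\big).
\]
For fixed $(r,\vartheta)$ this is a fixed point problem for a contraction of $\R^p$. Its solution is $C^1$ by the implicit function theorem. If the free boundary is the curve $r\mapsto rv+Y(r)$, with $Y\perp v$, then $\varphi_e=Y\cdot\nu_e$ solves the system at $\vartheta=0$. So $\varphi$ is admissible, and the ray is mapped to the free boundary.

(ii) The area element is a smooth function of the angle, of $\varphi/r$ and $\nabla\varphi$, and of the coefficients of $g$ at the displaced point. So it suffices to compute the second variation for $g=g_{\rm eucl}$ and $\varphi_0=0$. Locally $U_e=\varphi_e\nu_e+a\eta_e$ with $\eta_e$ constant, and the area element is $1+\partial_{\eta_e}a+\frac12|\nabla\varphi_e|^2$ up to cubic terms.
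\end{proof}

If $T_\varphi$ is area minimizing $\modp$ for $g$, then $\delta A_g(\varphi)(\zeta)=0$ for all compactly supported $\zeta$. Indeed, for Lipschitz $\zeta$ and small $t$, $T_{\varphi+t\zeta}$ is a competitor whose mass is at most the total area of its sheets, with equality at $t=0$.

\subsection{A three annuli lemma}
On the admissible $H^1$ functions on $\Lambda$, the form $\sum_e\int(\varphi_e')^2$ has discrete spectrum, and its kernel is $\cZ$. Denote the positive eigenvalues by $\gamma_i^2$, and fix $0<\gamma<\min\{1,\min_i\gamma_i\}$. A solution of $\bQ_0(\varphi,\cdot)=0$ has coefficients $a+b\log r$ along $\cZ$, and coefficients $ar^{\gamma_i}+br^{-\gamma_i}$ along the other eigenfunctions. Hence, for $0<|\beta|\le\gamma$:
\begin{itemize}
\item[(L1)] a solution on $\{r>0\}$ with $\|\varphi\|_s\le Cs^\beta$ for all $s>0$ is zero;
\item[(L2)] if $\beta<0$, a solution on $\{r>\rho\}$ with $\|\varphi\|_s\le Cs^\beta$ for $s\geq\rho$, and whose trace on $\{r=\rho\}$ is in $\cZ$, is zero.
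\end{itemize}
We will deal with functions which satisfy, for all compactly supported $\zeta$,
\begin{equation}\label{e:ineq}
|\bQ_0(\varphi,\zeta)|\le\int(\eps[\varphi]+\delta)[\zeta].
\end{equation}
For small $\eps$, testing with $\xi(r)^2\varphi$ gives the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\int\xi^2|\nabla\varphi|^2\le C\int\Big(|\xi'|^2+\frac{\xi^2}{r^2}\Big)|\varphi|^2+C\delta^2\int\xi^2 .
\end{equation}
It holds up to a boundary $\{r=\rho\}$ on which the trace of $\varphi$ is an element $c$ of $\cZ$, provided $\xi=1$ on $\{\rho<r<2\rho\}$. To see this, test with $\xi^2(\varphi-c)$, and absorb the resulting term $C|c|^2$ by the trace inequality $|c|^2\le\tau\int\xi^2|\nabla\varphi|^2+C_\tau\|\varphi\|_\rho^2$, with $\tau$ small. The next lemma is of the type introduced by Simon \cite{Simon}.

\begin{lemma}\label{l:three}
There are $L\geq4$ and $\eps>0$ with the following property. Let $\beta\in\{\gamma,-\gamma/2\}$ and $0\le\rho\le s$, and set $s':=\max\{\rho,s/L\}$. Let $\varphi$ satisfy \eqref{e:ineq} on $\{s'<r<2Ls\}$. If $\rho>s/L$, assume also that $\beta<0$ and that the trace of $\varphi$ on $\{r=\rho\}$ is in $\cZ$. Then
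\[
s^{-\beta}\|\varphi\|_s\le\tfrac12\sup_{s'\le t\le Ls}t^{-\beta}\|\varphi\|_t+L\delta s^{1-\beta}.
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $\varphi_k$ with $L=k$, $\eps=1/k$ and a fixed $\beta$. By scaling we can assume $s=1$ and $\|\varphi_k\|_1=1$. Then $\|\varphi_k\|_t\le2t^\beta$ in the stated range, $\delta_k\le1/k$, and we can assume $\rho_k\to\rho\in[0,1]$. By \eqref{e:cacc} a subsequence converges, weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, up to the boundary if $\rho>0$. The limit solves $\bQ_0(\varphi,\cdot)=0$ and has $\|\varphi\|_1=1$. This contradicts (L1) if $\rho=0$, and (L2) if $\rho>0$.
\end{proof}

We keep these values of $L$ and $\eps$ from now on.

\subsection{A singular Jacobi field}
This is the only place where the inequality $\dim\cZ>3$ is used.

\begin{lemma}\label{l:singular}
Let $\bQ=\delta^2A_g(\varphi_0)$ satisfy $|\bQ-\bQ_0|(\varphi,\zeta)\le\eps\int[\varphi][\zeta]$ on $\{0<r<4\}$. Let $\mathfrak S$ be a group of permutations of parallel sheets which fixes $\varphi_0$. Let $s_1,s_2,s_3$ be functionals of the form $\int(\alpha\cdot\nabla\zeta+\alpha_0\zeta/r)$, with bounded coefficients. Then there is an $\mathfrak S$-invariant function $G\neq0$ on $\{0<r<4\}$, with zero trace on $\{r=4\}$, such that
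\begin{itemize}
\item[(i)] $\bQ(G,\zeta)=0$ for all $\zeta$ compactly supported in $\{0<r<4\}$;
\item[(ii)] $\int_{\{s<r<2s\}}[G]^2\le Cs^{-\gamma}$ for $0<s\le2$;
\item[(iii)] $s_1(G)=s_2(G)=s_3(G)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For small $\rho$, consider the $\mathfrak S$-invariant $H^1$ functions on $\{\rho<r<4\}$ whose trace vanishes on $\{r=4\}$ and lies in $\cZ$ on $\{r=\rho\}$. The elements of $\cZ$ are $\mathfrak S$-invariant, and $\bQ$ satisfies G\aa rding's inequality. So $G\mapsto\bQ(G,\cdot)$ is a Fredholm operator of index $\dim\cZ\geq4$, from this space to the dual of the invariant functions with zero traces. Its kernel has dimension at least $4$. By averaging over $\mathfrak S$, the elements of the kernel solve the equation against all test functions.

We can thus choose $G_\rho\ne0$ in the kernel such that the three integrals $s_i(G_\rho)$, taken over $\{r>\rho\}$, vanish. Extend $G_\rho$ by zero for $r>4$, and normalize it so that
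\[
\sup_{s\geq\rho}s^{\gamma/2}\|G_\rho\|_s=1 .
\]
By Lemma \ref{l:three}, with $\delta=0$, the supremum is attained at some $s\geq2/L$. By \eqref{e:cacc}, the $G_\rho$ satisfy (ii) for $s\geq\rho$, uniformly in $\rho$. Hence a subsequence converges as $\rho\downarrow0$, weakly in $H^1$ on each set $\{\sigma<r<4\}$, to a function $G\neq0$ satisfying (i) and (ii). The region $\{r<\sigma\}$ contributes $O(\sigma^{1-\gamma/2})$ to $s_i(G_\rho)$, uniformly in $\rho$, so (iii) follows.
\end{proof}

\part{Nonlinear theory}

\section{Convergence to the tangent cone}

In this section we prove Proposition \ref{p:asymptotics}. We follow the scheme of White \cite{White83}, combined with the \L ojasiewicz inequality as in \cite{ESV}. A net of $C^1$ curves on the unit sphere is \emph{close to $\Lambda$} if it has the same graph as $\Lambda$, with repeated edges, and its curves are $C^1$-close to the corresponding edges.

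For positions $z=(z_v)$ of the nodes near those of $\Lambda$, let $\ell(z)$ be the length of the geodesic net with nodes $z$. We use analytic coordinates for $z$. All edges have length in $]0,\pi[$, so $\ell$ is real analytic. The \L ojasiewicz inequality gives $\kappa\in\,]0,1[$ such that, near $\Lambda$,
\begin{equation}\label{e:loj}
|\ell(z)-2\pi\Theta_\bC(0)|^{1+\kappa}\le C|\nabla\ell(z)|^2 .
\end{equation}
By (R3), the link of a vertex cone near $\bC$ is a critical point of $\ell$, so that cone has the same density as $\bC$. Together with the compactness in Proposition \ref{p:cones}, this proves the first claim of Proposition \ref{p:asymptotics}.

\begin{lemma}[Epiperimetric inequality]\label{l:epi}
Let $S$ be a net sufficiently close to $\Lambda$, and set $E:=\frac12\len(S)-\pi\Theta_\bC(0)$. There is a current $H$ in $\overline\bB_1$ with $\partial H=S$ $\modp$ and
\[
\mass(H)\le\tfrac12\len(S)-cE_+^{1+\kappa},
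\]
where $c=c(\bC)>0$.
\end{lemma}

\begin{proof}
Let $S_\rho$, $\rho\in[0,1]$, be a family of nets with $S_1=S$, whose curves are parametrized with bounded speed by maps $\omega_\rho$. The surface $H$ swept out by $\rho S_\rho$ has boundary $S$ $\modp$, because $p$ equally oriented curves meet at each node. Moreover
\begin{equation}\label{e:swept}
\mass(H)\le\int_0^1\rho\Big(\len(S_\rho)+C\int|\partial_\rho\omega_\rho|^2\Big)\,d\rho .
\end{equation}

Let $z$ be the nodes of $S$, and set $D:=\len(S)-\ell(z)\geq0$. In Fermi coordinates, each curve of $S$ is the graph of a $C^1$-small function $u$ over the geodesic with the same endpoints, and $u$ vanishes at the endpoints. The graph of $tu$ has length $\int(\cos^2(tu)+t^2u'^2)^{1/2}$. Since the geodesic is shorter than $\pi$, the derivative of this length in $t\in[0,1]$ is comparable to $t\|u\|_{H^1}^2$. In particular $D$ is comparable to $\sum\|u\|^2_{H^1}$.

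We try two families, depending on a small constant $\tau$. In the first we replace $u$ by $(1-\tau(1-\rho))u$. By \eqref{e:swept},
\[
\mass(H)\le\tfrac12\len(S)-(c\tau-C\tau^2)D .
\]
In the second we move the nodes to $z-\tau(1-\rho)\nabla\ell(z)$ and keep the functions $u$, reparametrized linearly. This gives
\[
\mass(H)\le\tfrac12\len(S)-(c\tau-C\tau^2)|\nabla\ell(z)|^2+CD .
\]
For $\tau$ small and fixed, the better of the two saves at least $c(D+|\nabla\ell(z)|^2)$. Since $2E=D+\ell(z)-2\pi\Theta_\bC(0)$, we conclude by \eqref{e:loj}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:asymptotics}]
Set $\Theta:=\Theta_T(q)$. We work with $T_j$ in normal coordinates for $g_j$ at $q_j$; everything below applies to $T$ as well. Let $\theta(r):=r^{-2}\|T_j\|(\bB_r)-\pi\Theta$ and $\tilde\theta(r):=\theta(r)+C_1r$. For $C_1$ large, the monotonicity formula gives $\tilde\theta\geq0$ and
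\begin{equation}\label{e:mono}
\int_{\bB_r\setminus\bB_s}\frac{|x^\perp|^2}{|x|^4}\,d\|T_j\|\le C\big(\tilde\theta(r)-\tilde\theta(s)\big).
\end{equation}
Since $T_j\to T$, the function $\tilde\theta$ is as small as we wish on $]0,2r_0]$ if $r_0$ is small and $j$ is large. By (R1), at every scale $r\le r_0$ the current is then close to some vertex cone of density $\Theta$. By (R3), the rescaled slice $S_r$ of $T_j$ by $\partial\bB_r$ is a net close to the link of that cone. These cones form a compact set, so Lemma \ref{l:epi} applies with uniform constants.

Set $E(r):=\frac12\len(S_r)-\pi\Theta$. Minimality and the coarea formula give
\[
\theta\le E-cE_+^{1+\kappa}+Cr,\qquad r\theta'\geq2(E-\theta)-Cr .
\]
Hence $r\theta'\geq2cE_+^{1+\kappa}-Cr$ and $E\geq\theta-Cr$. Choosing $C_1$ large and then $r_0$ small, we get $r\tilde\theta'\geq c\,\tilde\theta^{1+\kappa}$. Therefore
\[
\tilde\theta(2^{-k}r_0)\le Ck^{-1/\kappa}.
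\]
By \eqref{e:mono} and the Cauchy--Schwarz inequality, the integral of $|x^\perp||x|^{-3}$ over the region $\{2^{-2k}r_0<|x|<2^{-k}r_0\}$ is at most $Ck^{1/2-1/(2\kappa)}$. The exponent is negative, so we can sum over $k,2k,4k,\dots$

This integral bounds the mass of the radial projection of $T_j$ on the unit sphere. Thus, for $s<r\le 2^{-k}r_0$, the flat distance $\modp$ between $S_s$ and $S_r$ is at most $Ck^{1/2-1/(2\kappa)}$, uniformly for large $j$. Applied to $T$, this shows that its tangent cone $\bC$ is unique. Every limit of $(T_j)_{q_j,r_j}$ is a cone, by \eqref{e:mono}. For each fixed small $r$, the slices of $T_j$ at radius $r$ converge to that of $T$. So the same estimate shows that this cone is $\bC$.
\end{proof}

\section{Perturbing a vertex away}

In this section we prove Proposition \ref{p:persist}. Let $\bC$ be the tangent cone to $T_0$ at $q$, and let $\gamma$, $L$ and $\eps$ be as in Section \ref{s:linear}. For $0\le s\le1$ we consider the annuli
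\[
\cA_s:=\{2-s<r<8L+s\}\subset\bC .
\]

\subsection{The metric $g_0$}
Take normal coordinates for $g_*$ at $q$, dilate them, and multiply all metrics by the corresponding constant. By Proposition \ref{p:asymptotics}, (R3) and Lemma \ref{l:graphs}, we can arrange that $T_0=T_{\varphi_0}$ for $0<r<10L$. We can also arrange that the constant $\eps'$ of Lemma \ref{l:graphs}(ii) is as small as we wish there. Moreover $[\varphi_0]\to0$ as $r\to0$.

Away from the rays, $\varphi_0$ is smooth. By the maximum principle, two parallel sheets of $T_0$ are either equal or disjoint there. Let $\mathfrak S$ be the group of permutations of equal sheets.

We choose a smooth function $f_0\geq0$ on $\Sigma$, as small as we wish in $C^\infty$, which vanishes on $\spt(T_0)$ and has the following properties.
\begin{itemize}
\item[(P1)] Near each regular point of $T_0$ in $\bB_1$, $f_0$ is at least a positive multiple of $\dist^2(\cdot,\spt(T_0))$.
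\item[(P2)] There are $c_0,C_0>0$ such that, if $x\in\cA_1$ has angle $\vartheta>0$ and the point $y$ is within distance $c_0\vartheta$ of $x+U[\varphi_0](x)$, then
\[
f_0(y)\geq c_0\exp(-C_0\vartheta^{-1/4})\,\dist^2(y,\spt(T_0)).
\]
\end{itemize}
To construct it, take a Whitney covering of the relevant regular part of $T_0$ by balls so small that each doubled ball meets a single sheet. Let $\mu_i$ be the radii and $\xi_i$ associated cutoffs, and let $f_0$ be a small multiple of $\sum_ia_i\xi_i\dist^2(\cdot,\spt(T_0))$.

Distinct sheets meet transversally, so over $\cA_1$ the radii can be taken comparable to $\vartheta$. For those balls we set $a_i:=\exp(-\mu_i^{-1/4})$. Interior estimates for minimal surfaces bound the $C^k$ norm of $\xi_i\dist^2$ by $C_k\mu_i^{2-k}$, so this part of the series converges in $C^\infty$. For the other balls we let $a_i>0$ decrease fast enough.

Set $g_0:=(1+f_0)g_*$. Since $f_0\geq0$ vanishes on $T_0$, we have $g_0\in\cU$, with minimizer $T_0$. With the above choices, the form $\bQ:=\delta^2A_{g_0}(\varphi_0)$ satisfies
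\begin{equation}\label{e:Qclose}
|\bQ-\bQ_0|(\varphi,\zeta)\le\frac\eps2\int[\varphi][\zeta].
\end{equation}
Let $n$ be the unit normal of $T_0$, and let $N\zeta:=g_0(U[\zeta],n)$ be the normal displacement induced by $\zeta$. Pointwise $|N\zeta-\zeta|\le C\eps'|\zeta|$, so $N$ is invertible. It commutes with $\mathfrak S$.

We now assume that Proposition \ref{p:persist} fails for this $g_0$. Thus, for every sequence $g_j\to g_0$ in $\cU$, the minimizers $T_j$ have points $q_j\to q$ of density $\Theta_{T_0}(q)$.

\subsection{The perturbed minimizers}
Let $b$ be a smooth function with compact support in the regular part of $T_0$ parametrized by $\cA_0$. Define
\[
F_b(\zeta):=\int b\,N\zeta\,d\|T_0\|,
\]
where each sheet of the parametrization is counted separately. We write $\|F_b\|$ for the norm of $F_b$ in the dual of $H^1(\cA_0)$. Choose $f\in C^\infty(\Sigma)$, supported near $\spt(b)$, with $f=0$ and $\partial_nf=-b$ on $T_0$. Take $t_j\downarrow0$ and metrics
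\[
g_j=(1+t_jf+e_j)\,g_0\in\cU,\qquad\|e_j\|_{C^j}\le t_j^3 .
\]
Their minimizers $T_j$ converge to $T_0$ as varifolds. Let $y_j\in\R^3$ be the coordinates of $q_j$. Fix a cutoff $\xi_0$ which equals $1$ on $\bB_{1/4}$ and is supported in $\bB_{1/2}$, and set $\Psi_j(x):=x+\xi_0(x)y_j$.

We use Proposition \ref{p:asymptotics} at small scales, and (R3) on fixed annuli. Together with Lemma \ref{l:graphs}, they show that for large $j$
\[
(\Psi_j^{-1})_\sharp T_j=T_{\varphi_0+\psi_j}\quad\text{for }0<r<9L,\qquad\sup\,[\psi_j]\to0 .
\]
This current is stationary for $\Psi_j^*g_j$, and $T_{\varphi_0}$ is stationary for $g_0$. We subtract the two equations and expand to first order in $\psi_j$ and in the metric. This gives
\begin{equation}\label{e:difference}
\big|\bQ(\psi_j,\zeta)+s_{y_j}(\zeta)-t_jF_b(\zeta)\big|\le o(1)\int\big([\psi_j]+t_j+|y_j|\mathbf 1_{\{r<1\}}\big)[\zeta].
\end{equation}
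Here $s_y(\zeta)$ is the derivative of $\delta A_g(\varphi_0)(\zeta)$ at $g=g_0$, in the direction of the Lie derivative of $g_0$ along $\xi_0y$. It is linear in $y$ and does not depend on $b$. It has the form required in Lemma \ref{l:singular}, with coefficients supported in $\{r<1\}$.

\begin{lemma}\label{l:limit}
Up to a subsequence, $y_j/t_j\to y$, and $\psi_j/t_j$ converges to a function $\psi$, weakly in $H^1(\cA_0)$ and in $H^1_{\rm loc}(\{0<r<8L\})$. Moreover:
\begin{itemize}
\item[(i)] $\bQ(\psi,\zeta)+s_y(\zeta)=F_b(\zeta)$ for all $\zeta$ compactly supported in $\{0<r<8L\}$;
\item[(ii)] $\int_{\{s<r<2s\}}[\psi]^2\le C_b\,s^{2\gamma}$ for $s\le1$;
\item[(iii)] $\|\psi\|_{H^1(\cA_0)}\le C\|F_b\|$, and $\int_{\cA_0\cap\{\vartheta\geq\mu\}}|\psi|^2\le C_\mu F_b(\psi)$ for every $\mu>0$.
\end{itemize}
The constants $C$ and $C_\mu$ do not depend on $b$.
\end{lemma}

\begin{proof}
\textit{Step 1: comparison.} Set $D_j:=\int f_0\,d\|T_j\|_{g_*}$. We know that $\mass_{g_j}(T_j)\le\mass_{g_j}(T_0)$ and $\mass_{g_*}(T_j)\geq\mass_{g_*}(T_0)$. Since $f_0$ and $f$ vanish on $T_0$, it follows that
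\begin{equation}\label{e:energy}
D_j\le-t_j\int f\,d\|T_j\|_{g_0}+O(t_j^3)\le t_jF_b(\psi_j)+o(1)\,t_j\|\psi_j\|_{L^2(\cA_0)}+O(t_j^3).
\end{equation}

We claim that, for large $j$ and all $\mu\in\,]0,1[$,
\begin{equation}\label{e:pin}
\int_{\cA_1\cap\{\vartheta\geq\mu\}}|\psi_j|^2\le C\exp(C\mu^{-1/4})\,D_j .
\end{equation}
Fix a ray, a radius $r$ and a large constant $M$, and set $m:=|\psi_j|(r,0)$. Recall that $[\psi_j]\to0$ uniformly. So, for large $j$, we have $m/2\le|\psi_j|\le2m$ when $\vartheta\le2Mm$, and $|\psi_j|\le2\vartheta/M$ when $\vartheta\geq Mm$. If $\mu<Mm$, the integral of $|\psi_j|^2$ over $\mu\le\vartheta\le Mm$ is thus at most $16$ times the integral over $Mm\le\vartheta\le2Mm$.

It therefore suffices to consider $\vartheta\geq\max\{\mu,Mm\}$. If $M$ is large, (P2) applies to the corresponding points of $T_j$, and the sheet of $T_0$ nearest to each of them is its own. The sheets of $T_0$ are graphs with small slope. So the sum over the sheets of the squared distances from $\spt(T_0)$ is at least $c|\psi_j|^2$. The region $\vartheta\geq\vartheta_0$ is treated in the same way, and \eqref{e:pin} follows.

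\medskip

\textit{Step 2: the estimate away from the vertex.} The weight in \eqref{e:pin} degenerates at the rays. We remove the degeneracy by an iteration in the spirit of Domar \cite{Domar}. Set $I(s):=\int_{\cA_s}|\psi_j|^2$ and $\Phi_j:=t_j^2(\|F_b\|+o(1))^2$. Test \eqref{e:difference} with $\xi(r)^2\psi_j$, where $\xi=1$ on $\cA_s$ and $\xi=0$ outside $\cA_{s+\delta}$. We get
\begin{equation}\label{e:cacc2}
\int_{\cA_s}|\nabla\psi_j|^2\le C\delta^{-2}I(s+\delta)+C\Phi_j .
\end{equation}
The Poincar\'e inequality in the variable $\vartheta$ gives, for small $\mu$,
\[
I(s)\le C\mu^2\int_{\cA_s}|\nabla\psi_j|^2+C\int_{\cA_s\cap\{\vartheta\geq\mu\}}|\psi_j|^2 .
\]
Choose $\mu=c\delta$ with $c$ small, and use \eqref{e:pin} and \eqref{e:cacc2}:
\[
I(s)\le\tfrac12I(s+\delta)+C\exp(C\delta^{-1/4})D_j+C\Phi_j .
\]
We iterate this from $s=1/2$, with increments $\delta_i=1/(4i^2)$. Their sum is less than $1/2$, and $\sum_i2^{-i}e^{C\sqrt i}<\infty$. Hence $I(1/2)\le C(D_j+\Phi_j)$. By \eqref{e:cacc2} and \eqref{e:energy} we conclude that
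\begin{equation}\label{e:outer}
\|\psi_j\|_{H^1(\cA_0)}\le(C\|F_b\|+o(1))\,t_j,\qquad D_j\le C_b\,t_j^2 .
\end{equation}

\medskip

\textit{Step 3: the estimate near the vertex.} By \eqref{e:Qclose} and \eqref{e:difference}, $\psi_j$ satisfies \eqref{e:ineq} with $\delta=C_b(t_j+|y_j|)$. The quantity $M_j:=\sup_{s\le2}s^{-\gamma}\|\psi_j\|_s$ is finite, because $|\psi_j|\le Cr$ and $\gamma<1$. Lemma \ref{l:three} gives
\[
M_j\le\tfrac12\max\{M_j,\,C\|\psi_j\|_{L^2(\cA_0)}\}+C_b(t_j+|y_j|).
\]
So $M_j\le C_b(t_j+|y_j|)$, by \eqref{e:outer}.

Suppose that $|y_j|/t_j\to\infty$ along a subsequence. By \eqref{e:cacc} we can assume that $y_j/|y_j|\to\bar y$ and $\psi_j/|y_j|\to\bar\psi$ in $L^2_{\rm loc}$, with $|\bar y|=1$ and $\|\bar\psi\|_s\le C_bs^\gamma$. On compact parts of the regular set near $q$, the signed distance of $T_j$ from $T_0$ is
\[
N\psi_j+g_0(y_j,n)+o(|\psi_j|+|y_j|).
\]
Since $D_j=o(|y_j|^2)$, property (P1) implies $N\bar\psi+g_0(\bar y,n)=0$ near $q$. Letting $r\to0$ we find $\bar y\cdot\nu_e=0$ for every $e$. This is impossible, because $\bC$ is not translation invariant.

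Hence $|y_j|+M_j\le C_bt_j$, and by \eqref{e:cacc} we can pass to the limit. Property (i) follows from \eqref{e:difference}, and (ii) from the bound on $M_j$ and \eqref{e:cacc}. Property (iii) follows from \eqref{e:outer}, \eqref{e:pin} and \eqref{e:energy}.
\end{proof}

\subsection{Proof of Proposition \ref{p:persist}}
Let $G$ be given by Lemma \ref{l:singular}, for the functionals $s_y$ with $y$ in a basis of $\R^3$. Extend $G$ by zero for $r>4$. Fix a radial cutoff $\xi_1$, compactly supported in $\cA_0$ and equal to $1$ near $\{r=4\}$, and define
\[
F_*(\zeta):=\bQ(G,\xi_1\zeta),\qquad\zeta\in H^1(\cA_0).
\]
This functional is bounded and $\mathfrak S$-invariant. The function $\xi_1G$ has zero trace on $\{r=4\}$, so it can be used as a test function in Lemma \ref{l:singular}(i). Thus
\begin{equation}\label{e:FG}
F_*(G)=0 .
\end{equation}

Let $b$, $\psi$ and $y$ be as in Lemma \ref{l:limit}. We test Lemma \ref{l:limit}(i) with $G$, and Lemma \ref{l:singular}(i) with $(1-\xi_1)\psi$, after cutting both off at a small radius $\sigma$. By the two growth estimates (ii), the errors are $O(\sigma^{\gamma/2}+\sigma^{1-\gamma/2})$. Letting $\sigma\downarrow0$ and using $s_y(G)=0$, we obtain
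\begin{equation}\label{e:pairing}
F_b(G)=\bQ(\psi,G)=\bQ(G,\psi)=F_*(\psi).
\end{equation}

Next, $F_*$ belongs to the closure of the linear space $\{F_b\}$ in the dual of $H^1(\cA_0)$. Indeed, suppose that $F_b(\zeta)=0$ for every $b$. Then the average of $N\zeta$ over $\mathfrak S$ vanishes, and so does the average of $\zeta$. Hence $F_*(\zeta)=0$, and the claim follows from the Hahn--Banach theorem.

Choose $b_k$ with $F_{b_k}\to F_*$, and let $\psi^k$ be the corresponding functions. They are bounded in $H^1(\cA_0)$ by Lemma \ref{l:limit}(iii). So \eqref{e:pairing} and \eqref{e:FG} give
\[
F_{b_k}(\psi^k)=F_*(\psi^k)+o(1)=F_{b_k}(G)+o(1)\longrightarrow F_*(G)=0 .
\]
By the second part of Lemma \ref{l:limit}(iii), $\psi^k\rightharpoonup0$ in $H^1(\cA_0)$. We pass to the limit in Lemma \ref{l:limit}(i), recalling that $s_y$ is supported in $\{r<1\}$. For every $\zeta$ compactly supported in $\cA_0$ we find
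\[
\bQ(G,\zeta)=F_*(\zeta)=\lim_kF_{b_k}(\zeta)=\lim_k\bQ(\psi^k,\zeta)=0 .
\]
So $G$ solves $\bQ(G,\cdot)=0$ across $\{r=4\}$ as well.

For $\zeta$ supported away from the rays, $\bQ(G,\zeta)$ is the usual second variation of the minimal sheets of $T_0$, evaluated on the normal components $NG$ and $N\zeta$. Hence $NG$ solves the Jacobi equation in the interior of each sheet, and it vanishes for $r>4$. By unique continuation $NG=0$. Then $G=0$, which is a contradiction. \qed

\section{Conclusion}

\subsection{Counting vertices}
Near a given metric, the masses of the minimizers are uniformly bounded, and so are their densities. By Proposition \ref{p:asymptotics}, the densities of their vertices belong to a finite subset of $]p/2,\infty[$. By upper semicontinuity, a limit of vertices of converging minimizers is therefore a vertex.

Moreover, let $T_j\to T$ and $q_j\to q$ be as in Proposition \ref{p:asymptotics}. There cannot be vertices $q_j'\neq q_j$ of $T_j$ with $q_j'\to q$. Otherwise, rescaling by $|q_j-q_j'|$, we would find a point of $\bC\setminus\{0\}$ with density larger than $p/2$, against Proposition \ref{p:cones}(iv). Taking $T_j=T$, we see in particular that each minimizer has finitely many vertices.

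\subsection{Proof of Theorem \ref{t:generic}}
Let $\mathscr G$ be the set of metrics for which no minimizer in the fixed class has a vertex. It is open, by (R1) and the preceding remarks.

Suppose that $\mathscr G$ is not dense. Then it misses a nonempty open set $\mathscr O$, which we can take so small that the densities are uniformly bounded. For $g\in\mathscr O\cap\cU$, let $\Theta(g)>p/2$ be the largest density of the minimizer, and let $n(g)$ be the number of points where it is attained. Since $\Theta(g)$ takes finitely many values, we can choose $g_*\in\mathscr O\cap\cU$ for which the pair $(\Theta,n)$ is lexicographically least. Let $q$ be a point of density $\Theta(g_*)$ of its minimizer $T_0$. Let $g_0\in\mathscr O$ and $g_j\to g_0$ be given by Proposition \ref{p:persist}, and let $T_j$ be the minimizer for $g_j$.

For large $j$ we have $g_j\in\mathscr O\cap\cU$, and $\Theta(g_j)\le\Theta(g_*)$ by upper semicontinuity. The choice of $g_*$ forces $\Theta(g_j)=\Theta(g_*)$ and $n(g_j)\geq n(g_*)$. The points of $T_j$ with this density accumulate only at the $n(g_*)$ points of $T_0$ with the same density, and at most one of them lies near each. So exactly one lies near each, and in particular one converges to $q$. This contradicts Proposition \ref{p:persist}. Hence $\mathscr G$ is dense. Intersecting over the finitely many homology classes proves the first statement.

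Finally, let $T$ be a minimizer without vertices. By (R2) and (R3), each singular point is either flat, with multiplicity $p/2$, or lies on a classical free boundary. If $p$ is odd there are no flat singular points. Then $\Sing(T)$ is a compact one-dimensional manifold without boundary, which is (i). If $p$ is even, the flat singular points form a compact set, because the classical free boundary is relatively open in $\Sing(T)$. This set is discrete by \cite{SSS}, hence finite, which is (ii). \qed

\end{document}
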